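\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\SU}{\mathcal{SU}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
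\LARGE{The generic Coble quartic is not stably rational\\ over its field of definition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\footnotesize\noindent
Let $C$ be the generic curve of genus $g\geq 3$, defined over the function field of $\mathcal{M}_g$ in characteristic different from 2. We prove that the moduli space $\SU_C(2)$ of semi-stable rank 2 bundles with trivial determinant is not stably rational over this field and has no decomposition of the diagonal. The bound on the genus is sharp, and the first case is the Coble quartic. The same holds in every even rank for $g\geq 4$. The obstruction is an explicit class in unramified cohomology, of degree 5 in rank 2. It also shows that a positive proportion of plane quartics over $\QQ$ have a Coble quartic that is not stably rational over $\QQ$.
\end{abstract}

\parindent=0pt
\parskip=5pt

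\section*{Introduction}

Let $C$ be a smooth projective curve of genus $g\geq 2$ over a field $K$, and let $\SU_C(r)$ be the moduli space of semi-stable bundles of rank $r$ and trivial determinant. In genus 2 one has $\SU_C(2)\cong|2\Theta|\cong\pr^3$ \cite{nr69}. For a plane quartic, $\SU_C(2)$ is the Coble quartic in $|2\Theta|\cong\pr^7$, which is singular along the Kummer variety \cite{nr87}. Bolognesi \cite{bol} showed that in genus 2 the classifying map of a space of extensions induces a conic bundle over a blow-up of $\SU_C(2)$, degenerating on the Kummer surface. Alzati and Bolognesi \cite{ab} used extensions to describe the birational structure of $\SU_C(2)$ in higher genus.

Behind these descriptions lies the classical question whether $\SU_C(2)$ is rational. When rank and degree are coprime, the moduli space with fixed determinant is rational, by Newstead \cite{new} in rank 2 and by King and Schofield \cite{ks} in general. The construction is uniform in the curve: it works over any infinite field over which $C$ has a point \cite{hof}. The isomorphism with $\pr^3$ in genus 2 is also defined over the field of the curve. Rationality has been expected for $\SU_C(2)$ in every genus, and Sink and Tevelev \cite{st} have given evidence for this from derived categories.

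We show that no uniform construction exists once $g\geq 3$. Throughout the introduction $(g,r)$ is a pair such that
\begin{equation}\label{range}
g\geq 3\ \text{ and }\ r\equiv 2 \bmod 4,\qquad\text{or}\qquad g\geq 4\ \text{ and }\ r\text{ is even.}
\end{equation}

\begin{main}\label{A}
Let $k$ be a field of characteristic different from 2, let $j\geq 0$, and let $C$ be the generic $j$-pointed curve of genus $g$, over $K_0=k(\mathcal{M}_{g,j})$. Then, over $K_0$:
\begin{enumerate}
\item $\SU_C(r)$ is neither stably rational nor retract rational;
\item no smooth projective model of $\SU_C(r)$ has an integral Chow decomposition of the diagonal;
\item $\SU_C(r)$ is not stably birational to a variety of dimension less than $g$.
\end{enumerate}
This remains true after adjoining to $K_0$ the 2-torsion points of the Jacobian, and after any further extension of odd degree.
\end{main}

\begin{main}\label{B}
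Let $r\equiv 2\bmod 4$. Assertions 1--3 hold over $\QQ$ for a positive proportion of plane quartics, ordered by the height of their equations, and for explicit hyperelliptic curves of every genus $g\geq 3$. One such curve is
$$y^2=x(x-2)(x-2\cdot 5^2)(x-5^3)(x-5^5)(x-2\cdot 5^7)(x-2\cdot 5^9).$$
\end{main}

\begin{maincor}\label{Cc}
Over $\mathbb{C}$, suppose that $\mathcal{M}_{g,j}$ is not uniruled, as is the case for $g\geq 24$ \cite{eh}. Then the total space of the family of the varieties $\SU_C(r)$ over $\mathcal{M}_{g,j}$ is not stably birational to $\mathcal{M}_{g,j}$.
\end{maincor}

Theorems \ref{A} and \ref{B} concern rationality over the stated fields. Our obstruction vanishes over the algebraic closure, so we do not decide whether $\SU_C(2)$ is stably rational for an individual complex curve.

The obstruction is built from the Brauer class $\alpha$ that prevents the existence of a universal bundle. For $g=r=2$ this is the class of the conic bundle of \cite{bol}. Every $\xi\in\Pic^0(C)$ determines a function $\nu(\xi)$ on $\SU_C(2)$, defined up to factors that $\alpha$ annihilates. We consider
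$$u=\alpha\cup\nu(\xi_1)\cup\nu(\xi_2)\cup\nu(\xi_3)\in H^5\big(K(\SU_C(2)),\ZZ/2\big).$$
The main point is that \emph{all the residues of $u$ vanish if $\xi_1,\xi_2,\xi_3$ become divisible by 2 over the three quadratic subfields of a biquadratic extension of $K$, one for each.} We prove this in Section 1, in a form that does not mention vector bundles. In Section 2 we construct the class on $\SU_C(r)$. In Section 3 we show that it is non-constant for curves close to a union of twisted Tate curves, and we deduce the theorems.

Several ideas come from earlier work. The use of higher unramified cohomology is due to Colliot-Th\'el\`ene and Ojanguren \cite{cto}. The symbol $\nu$ is modelled on the pairing of Tate and Lichtenbaum \cite{lic}, applied here to the degree 3 invariant of torsors under $SL_1(A)$. A quaternion algebra split by the three subfields of a biquadratic extension was used by Florence and Reichstein \cite{fr} to find irrational forms of $\overline{\mathcal{M}}_{0,n}$; see also \cite{htz}. The detection of cup products by Tate curves follows Gabber's appendix to \cite{ct}.

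\section{Symbols on a curve}

\subsection{Preliminaries on unramified cohomology}

We fix an even integer $r$ and denote by $n$ the largest power of 2 dividing it. In Sections 1 and 2, $K$ is a field of characteristic different from 2 containing a primitive $2n$-th root of unity, and $F$ is an extension of $K$.

We identify $\mu_n$ with $\ZZ/n$ and write $H^m(F)=H^m(F,\ZZ/n)$. An element $c\in F^*$ has a class $(c)\in H^1(F)$, and $H^2(F)$ is the $n$-torsion of the Brauer group. The elements of $H^1(F)$ killed by 2 are the classes $\epsilon_d=\frac n2(d)$. The product $\epsilon_d\cup(c)$ is the class of the quaternion algebra $(d,c)$.

A discrete valuation $v$ of $F$, trivial on $K$ and with residue field $\kappa$, gives a residue $\partial_v:H^m(F)\to H^{m-1}(\kappa)$. For a unit $c$ we have $\partial_v(\gamma\cup(c))=\partial_v\gamma\cup(\bar c)$. The group $H^m_{nr}(F/K)$ is the intersection of the kernels of all the $\partial_v$. A class is \emph{constant} if it comes from $H^m(K)$.

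\begin{prop}[\cite{cto}, {\cite[\S 2]{mer}}]\label{known}
Let $X$ be a geometrically integral $K$-variety. The group $H^m_{nr}(K(X)/K)$ is a stable birational invariant of $X$. It consists of constant classes if $X$ is retract rational, or if a smooth projective model of $X$ has an integral Chow decomposition of the diagonal.
\end{prop}

\subsection{Admissible pairs}

Let $C$ be a smooth, projective, geometrically connected curve over $F$. If $f\in F(C)^*$ and $D=\sum m_zz$ is a divisor disjoint from $\dv f$, we put $f(D)=\prod N_{F(z)/F}(f(z))^{m_z}$. For a cohomology class $\gamma$ of $F$ we put
$$N_\gamma=\{c\in F^*\mid \gamma\cup(c)=0\}.$$
This subgroup contains $F^{*n}$.

\begin{defi}
The pair $(\gamma,f)$ is admissible if $\ord_x(f)\cdot\gamma_{F(x)}=0$ for every closed point $x$ of $C$.
\end{defi}

\begin{lem}\label{weil}
If $(\gamma,f)$ is admissible, then $D\mapsto f(D)$ defines a homomorphism
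$$\nu_f:\Pic^0(C)\lra F^*/N_\gamma .$$
\end{lem}

\textit{Proof:} Every divisor class has a representative disjoint from $\dv f$. If $D=\dv\varphi$ is disjoint from $\dv f$, Weil reciprocity gives $f(D)=\varphi(\dv f)$. By the projection formula,
$$\gamma\cup(f(D))=\sum_x\Cor_{F(x)/F}\big(\ord_x(f)\,\gamma_{F(x)}\cup(\varphi(x))\big)=0.\qquad\square$$

Admissibility and $\nu_f$ are compatible with extensions of $F$. They do not change when $f$ is multiplied by a constant. For a tuple $\xi=(\xi_1,\dots,\xi_m)$ in $\Pic^0(C)$ we obtain a well defined class
$$U_\xi(\gamma,f)=\gamma\cup(\nu_f(\xi_1))\cup\dots\cup(\nu_f(\xi_m)).$$

\subsection{The vanishing of the residues}

From now on $C$ is defined over $K$.

\begin{defi}\label{klein}
Put $m_0=3$ if $n=2$, and $m_0=4$ if $n>2$. A Klein system on $C$ is a tuple $\xi=(\xi_1,\dots,\xi_m)$ in $\Pic^0(C)$, with $m\geq m_0$, for which there exist $d_1,\dots,d_m\in K^*$ such that
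\begin{enumerate}
\item $d_1d_2d_3$ is a square;
\item for each $i$, the class $\xi_i$ is divisible by $n$ in $\Pic^0(C_{K(\sqrt{d_i})})$.
\end{enumerate}
\end{defi}

\begin{thm}\label{unram}
Let $\xi$ be a Klein system of length $m$, and let $(\alpha,f)$ be an admissible pair on $C_F$ with $\alpha\in H^2(F)$. Then $U_\xi(\alpha,f)\in H^{m+2}_{nr}(F/K)$.
\end{thm}

The residues of this class are symbols of the same kind, with $\alpha$ replaced by a class of degree 1. We treat those first.

\begin{lem}\label{vanish}
Let $\xi$ be a Klein system, and let $(\chi,f)$ be an admissible pair on $C_F$ with $\chi\in H^1(F)$. Then $U_\xi(\chi,f)=0$.
\end{lem}

\textit{Proof:} Let $c_i\in F^*$ represent $\nu_f(\xi_i)$. By Lemma \ref{weil} and condition 2,
\begin{equation}\label{dies}
\chi\cup(c_i)\ \text{ vanishes over }\ F(\sqrt{d_i}).
\end{equation}

Suppose first that $2\chi=0$, so that $\chi=\epsilon_\delta$ for some $\delta$. The quaternion algebra $(\delta,c_i)$ is split by $F(\sqrt{d_i})$, hence it is isomorphic to $(d_i,e_i)$ for some $e_i\in F^*$. The common slot theorem \cite[III.4.13]{lam} gives $z_i\in F^*$ with
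$$(\delta,c_i)\cong(\delta,z_i)\cong(d_i,z_i).$$
Put $Z=(z_1)\cup(z_2)\cup(z_3)$ and $X=\epsilon_\delta\cup(c_1)\cup(c_2)\cup(c_3)$. All the products below are killed by 2, so we may permute their factors. The first isomorphism lets us replace the $c_i$ by the $z_i$ one at a time, and gives $X=\epsilon_\delta\cup Z$. The second gives
$$X=\epsilon_{d_1}\cup Z=\epsilon_{d_2}\cup Z=\epsilon_{d_3}\cup Z.$$
Adding these three equalities we find
$$X=3X=\epsilon_{d_1d_2d_3}\cup Z=0.$$
Since $U_\xi(\chi,f)$ is a multiple of $X$, it vanishes.

Suppose now that $2\chi\neq 0$. Then $n>2$ and $m\geq 4$. By (\ref{dies}) we have $2\chi\cup(c_4)=0$. Hence $c_4=N_{L/F}(c')$ for some $c'\in L^*$, where $L/F$ is the cyclic extension defined by $2\chi$. The projection formula gives
$$\chi\cup(c_1)\cup(c_2)\cup(c_3)\cup(c_4)=\Cor_{L/F}\big(\chi_L\cup(c_1)\cup(c_2)\cup(c_3)\cup(c')\big).$$
As $2\chi_L=0$, the first case over $L$ shows that $\chi_L\cup(c_1)\cup(c_2)\cup(c_3)=0$. $\square$

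\medskip

\textit{Proof of Theorem \ref{unram}:} Let $v$ be a discrete valuation of $F$, trivial on $K$. We may assume that $F$ is complete, with valuation ring $B$ and residue field $\kappa$. The scheme $C_B=C\times_K\Spec B$ is regular and its special fiber $C_\kappa$ is integral. After scaling $f$, we may assume that it is a unit at the generic point of $C_\kappa$. Let $\bar f$ be its reduction and put $\chi=\partial_v\alpha$.

We claim that $(\chi,\bar f)$ is admissible on $C_\kappa$. For a closed point $x$ of $C_F$, let $e_x$ be the ramification index of $F(x)/F$ and $\kappa_x$ the residue field of $F(x)$. Taking the residue of $\ord_x(f)\,\alpha_{F(x)}=0$ we get
$$\ord_x(f)\,e_x\,\chi_{\kappa_x}=0.$$
The divisor of $\bar f$ is the specialization of that of $f$. So for a closed point $y$ of $C_\kappa$ we have
$$\ord_y(\bar f)=\sum_{x}\ord_x(f)\,e_x\,[\kappa_x:\kappa(y)],$$
where $x$ runs over the points that specialize to $y$. Therefore
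$$\ord_y(\bar f)\,\chi_{\kappa(y)}=\sum_x\Cor_{\kappa_x/\kappa(y)}\big(\ord_x(f)\,e_x\,\chi_{\kappa_x}\big)=0,$$
which proves the claim.

The zeros and poles of $f$ specialize to finitely many points of $C_\kappa$. Choose divisors $D_i$ on $C$, representing $\xi_i$, whose pull-backs to $C_\kappa$ avoid these points. Then $f$ is invertible along the support of $(D_i)_B$. Hence $f(D_i)$ is a unit of $B$, with reduction $\bar f(D_i)$. It follows that
$$\partial_vU_\xi(\alpha,f)=U_\xi(\chi,\bar f),$$
and this is zero by Lemma \ref{vanish}. $\square$

\section{The unramified class}

\subsection{Twisted bundles}

Let $A$ be a central simple $F$-algebra of degree $r$. We put
$$\alpha_A=\frac rn[A]\in H^2(F).$$

\begin{defi}
An $A$-bundle on an $F$-scheme is a locally free left $A\otimes\OO$-module $\E$ of rank one, together with a map $N:\E\to\OO$ that sends local generators to units and satisfies $N(as)=\Nrd(a)N(s)$.
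\end{defi}

Equivalently, it is a torsor under $SL_1(A)$. Over a splitting field we have $A=\End(W)$ and $\E=W\otimes E$, where $E$ is a bundle of rank $r$ with trivialized determinant. On a projective, geometrically integral curve, the module $\E$ determines $N$ up to a scalar.

\begin{lem}\label{adm}
Let $\E$ be an $A$-bundle on a smooth, projective, geometrically connected curve $C$ over $F$. Let $s$ generate $\E$ at the generic point and put $f=N(s)$. Then $(\alpha_A,f)$ is admissible, and $\nu_f$ does not depend on $s$.
\end{lem}

\textit{Proof:} Let $x$ be a closed point and $\Lambda=A\otimes\OO_{C,x}$. Write $s=as_0$, with $s_0$ a generator at $x$, so that $\ord_xf=\ord_x\Nrd(a)$. It is enough to show that this integer is divisible by $\ind A_{F(x)}$. Multiplying $a$ by a uniformizer changes it by $r$, so we may assume that $a\in\Lambda$. The module $\Lambda/\Lambda a$ has length $r\ord_x\Nrd(a)$ over $\OO_{C,x}$. Each of its simple factors over $\Lambda$ has dimension $r\ind A_{F(x)}$ over $F(x)$. This gives the divisibility.

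Let $s'=as$ be another generic generator, and let $D$ be a divisor along which both $s$ and $s'$ generate $\E$. The two values of $f(D)$ differ by a product of norms of the elements $\Nrd(a(z))^{\pm1}\in F(z)^*$, for $z$ in the support of $D$. A reduced norm is a product of norms from finite splitting fields \cite[\S 2.6]{gs}. By the projection formula the quotient of the two values lies in $N_{\alpha_A}$. $\square$

We may therefore write $\nu_\E=\nu_f$ and $U_\xi(\E)=U_\xi(\alpha_A,f)$. If $C$ is a nodal curve whose components are smooth and geometrically irreducible, and $\xi$ is a line bundle of degree zero on each of them, we define $\nu_\E(\xi)$ as the product of the values on the components.

The examples will come from the following converse.

\begin{lem}\label{real}
Let $Q$ be a quaternion algebra over $F$ and $A=M_{r/2}(Q)$, so that $\alpha_A=[Q]$. If $([Q],f)$ is admissible on a smooth curve $C$, then $f=N(s)$ for some $A$-bundle on $C$ and some generic generator $s$.
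\end{lem}

\textit{Proof:} For each $x$ in the support of $\dv f$ we choose $q_x\in(Q\otimes F(C))^*$ with $\ord_x\Nrd(q_x)=-\ord_xf$. If $\ord_xf$ is even, we take a power of a uniformizer. If it is odd, $Q$ splits over $F(x)$, hence over the completion of $F(C)$ at $x$, and $q_x$ exists by approximation. At the other points we put $q_x=1$. Let $\E\subset A\otimes F(C)$ be the subsheaf with stalks
$$\E_x=(A\otimes\OO_{C,x})\cdot\mathrm{diag}(q_x,1,\dots,1).$$
We put $N=f\cdot\Nrd$ and $s=1$. $\square$

\subsection{The class on the moduli space}

Let $C$ be a smooth curve of genus at least 2 over $K$, with a rational point, and let $M=\SU_C(r)$.

Every $F$-point of the stable locus of $M$ comes from an $A$-bundle on $C_F$, for some $A$. We recall the argument. The corresponding stable bundle $E$ is defined over a finite separable extension of $F$. Let $\E_0$ be an indecomposable summand of its direct image on $C_F$. Geometrically $\E_0\cong E^{\oplus i}$ for some $i$, so $\End(\E_0)$ is a central division algebra of degree $i$. It acts on the fiber at the rational point, which has dimension $ir$, so $i$ divides $r$. We take $\E=\E_0^{\oplus r/i}$ and $A=\End(\E)$. The reduced norm of the transition functions of $\E$ defines a line bundle that is geometrically $\det E$. It is therefore trivial, and this gives $N$.

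Two bundles on $C_F$ that are geometrically isomorphic are isomorphic. So the pair $(A,\E)$ is determined by the point of $M$, up to isomorphism and a scaling of $N$.

Let $\xi$ be a Klein system of length $m$ on $C$, and let $\E_{gen}$ correspond to the generic point of $M$. By Lemma \ref{adm} and Theorem \ref{unram} we obtain
$$u_\xi=U_\xi(\E_{gen})\in H^{m+2}_{nr}(K(M)/K).$$

\begin{thm}\label{crit}
Suppose that $U_\xi(\E)\neq 0$ for some extension $F/K$, some algebra $A$ and some $A$-bundle $\E$ on $C_F$. Then $u_\xi$ is not constant.
\end{thm}

No stability is assumed for $\E$. We need a lemma on families, which we state for nodal curves since we will use it again.

\begin{lem}\label{fam}
Let $S$ be a smooth $F$-variety and $\CC\to S$ a flat projective family of connected nodal curves. Let $\xi_1,\dots,\xi_m$ be line bundles on $\CC$, of degree zero on every component of every fiber. Let $\E$ be an $A$-bundle on the fiber over $s_0\in S(F)$. Then there exist
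\begin{enumerate}
\item a smooth morphism $R\to S$, with $R$ connected, and a point $\rho_0\in R(F)$ over $s_0$;
\item an $A$-bundle on $\CC_R$ with fiber $\E$ at $\rho_0$, defining a smooth morphism from $R$ to the stack of $A$-bundles on $\CC/S$;
\item units $h_1,\dots,h_m$ on $R$ such that $h_i(\rho)$ represents $\nu_{\E_\rho}(\xi_i)$, for every field-valued point $\rho$ whose fiber has smooth, geometrically irreducible components.
\end{enumerate}
\end{lem}

\textit{Proof:} The stack of $SL_1(A)$-torsors on $\CC/S$ is algebraic. It is smooth over $S$, since the group is smooth and the obstructions lie in a coherent $H^2$ of a curve. A field-valued point of an algebraic stack lifts to some smooth chart \cite[Th\'eor\`eme 6.3]{lmb}. This gives 1 and 2.

After shrinking $R$ around $\rho_0$, we can write $\xi_i=\OO(D_i^+-D_i^-)$, where the $D_i^\pm$ are effective divisors, finite and flat over $R$ and disjoint from the nodes. The bundle is free over the semi-local ring of $\CC_R$ at the points of these divisors above $\rho_0$. Shrinking $R$ again, we get a generator $s$ on a neighbourhood of all the $D_i^\pm$. We let $h_i$ be the norm of $N(s)$ from $D_i^+$ to $R$, divided by its norm from $D_i^-$ to $R$. $\square$

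\medskip

\textit{Proof of Theorem \ref{crit}:} Suppose that $u_\xi$ is the image of $c\in H^{m+2}(K)$. We show that $U_\xi(\E)=c_F$ for all $F$, $A$ and $\E$.

Apply Lemma \ref{fam} with $S=\Spec F$. Geometrically, the stack of $A$-bundles is the stack of $SL_r$-bundles on $C$, which is irreducible. Hence the bundle at the generic point of $R$ is stable, and it defines a dominant rational map $R\dashrightarrow M_F$. By the uniqueness of $(A,\E)$ noted above,
$$\alpha_A\cup(h_1)\cup\dots\cup(h_m)=c\qquad\text{in }H^{m+2}(F(R)).$$
The completed local ring of $R$ at $\rho_0$ is $F[[\tau_1,\dots,\tau_e]]$, and in it $h_i/h_i(\rho_0)$ is an $n$-th power. So $U_\xi(\E)$ and $c$ agree over $F((\tau_1))\cdots((\tau_e))$. Restriction from $F$ to this field is injective, hence $U_\xi(\E)=c_F$.

Now take $F=K$, $A=M_r(K)$ and the trivial $A$-bundle. Then $\alpha_A=0$, so $c=0$. Thus $U_\xi(\E)=0$ for every $\E$, contrary to the hypothesis. $\square$

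\section{Non-vanishing of the class}

In this section $K$ is a complete discretely valued field, with valuation $v$, uniformizer $\pi$ and residue field $\kappa$ of characteristic different from 2. We assume that $K$ contains a primitive $2n$-th root of unity and a unit $w$ that is not a square. In particular $-1$ is a square. We fix $g\geq m_0$, which is condition (\ref{range}), and put
$$d_1=w,\qquad d_2=\pi,\qquad d_3=w\pi,\qquad d_i=w\quad(3<i\leq g).$$
Let $F$ be the completion of $K(T_1,\dots,T_g)$ for the Gauss valuation. Its residue field is $\kappa(T_1,\dots,T_g)$. We put
$$Q=(w,\pi)_F,\qquad A=M_{r/2}(Q),\qquad \alpha=\alpha_A=\epsilon_w\cup(\pi).$$
Each field $F(\sqrt{d_i})$ is a quadratic extension of $F$ that splits $Q$. We write $a\equiv b$ if $a/b$ is a square. Since $2\alpha=0$, all squares lie in $N_\alpha$.

\begin{lem}\label{symbol}
For $m\leq g$, the class $\alpha\cup(\pi T_1)\cup\dots\cup(\pi T_m)$ is not zero.
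\end{lem}

\textit{Proof:} We have $\alpha\cup(\pi)=\alpha\cup(-1)=0$. So the class equals $\epsilon_w\cup(\pi)\cup(T_1)\cup\dots\cup(T_m)$. Its iterated residue at $\pi,T_1,\dots,T_m$ is $\epsilon_{\bar w}\in H^1(\kappa)$, the character of a non-trivial quadratic extension. $\square$

\subsection{A union of twisted Tate curves}

Let $X$ be the Tate curve over $K$ with period $\pi^{2n}$. All its $2n$-torsion points are rational. In particular its 4-torsion is rational, so the differences of the roots of a Weierstrass cubic are squares. Thus $X$ has an equation
$$y^2=x(x-1)(x-\lambda),\qquad v(\lambda)=n\geq 2.$$
For $1\leq i\leq g$ let $X_i$ be the quadratic twist
$$d_iy^2=x(x-1)(x-\lambda).$$
We attach $X_1,\dots,X_g$, at their points at infinity, to $g$ distinct rational points of $\pr^1$. This gives a stable curve $C_0$ over $K$ of compact type and genus $g$, with Jacobian $\prod X_i$.

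Let $\xi_i\in\Pic^0(C_0)$ be the class of the divisor $(0,0)-(1,0)$ on $X_i$. It has order 2, and $X_i\cong X$ over $K(\sqrt{d_i})$. Hence $\xi_i=n\mu_i$ for some $\mu_i$ defined over $K(\sqrt{d_i})$.

\begin{lem}\label{tate}
There is an $A$-bundle $\E$ on $(C_0)_F$ such that $\nu_\E(\xi_i)=\pi T_i$ for all $i$.
\end{lem}

\textit{Proof:} Put $t_i=\pi T_i$ and consider the function $f_i=(x-t_i)/d_i$ on $(X_i)_F$. Since $0<v(t_i)<v(\lambda)$, we have
$$t_i(t_i-1)(t_i-\lambda)\equiv -t_i^2\equiv 1.$$
So $f_i$ has a single zero, with residue field $F(\sqrt{d_i})$, and a double pole at infinity. The pair $(\alpha,f_i)$ is therefore admissible, and
$$\nu_{f_i}(\xi_i)=\frac{-t_i}{1-t_i}\equiv \pi T_i .$$
Lemma \ref{real} gives an $A$-bundle $\E_i$ on $(X_i)_F$. In that construction we may take $q_\infty=x/y$. The function $f_i\cdot(x/y)^2$ has value 1 at infinity, so the fiber of $\E_i$ there is a trivial $SL_1(A)$-torsor. We can thus glue the $\E_i$ to the trivial $A$-bundle on $\pr^1$. As $\xi_i$ is trivial on the components other than $X_i$, the resulting bundle has the required symbols. $\square$

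\subsection{Smoothing}

Let $H$ be the Hilbert scheme of tricanonically embedded stable curves of genus $g$. It is smooth over $\ZZ$, with irreducible geometric fibers \cite{dm}. Choose a point $s_0\in H(K)$ representing $C_0$.

\begin{thm}\label{open}
There is a neighbourhood $V$ of $s_0$ in $H(K)$, for the topology of the valuation, such that every smooth curve $C$ in $V$ has the following properties.
\begin{enumerate}
\item $C$ has a rational point, and the 2-torsion of its Jacobian is rational.
\item There are a Klein system $(\xi_1,\dots,\xi_g)$ on $C$ and an $A$-bundle $\E$ on $C_F$ with $\nu_\E(\xi_i)=\pi T_i$ for all $i$.
\end{enumerate}
\end{thm}

\textit{Proof:} We use the implicit function theorem: over a complete valued field, a smooth morphism is open on rational points.

Let $H^\circ\subset H_K$ be the open set of curves of compact type, and let $\mathcal{J}\to H^\circ$ be the relative Jacobian, which is an abelian scheme. Let $Z_i$ be the scheme of pairs
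$$(\xi,\mu)\in\mathcal{J}\times_{H^\circ}\mathcal{J}_i,\qquad n\mu=\xi,$$
where $\mathcal{J}_i$ is the Weil restriction to $H^\circ$ of $\mathcal{J}_{K(\sqrt{d_i})}$. Multiplication by $n$ is \'etale, so $Z_i$ is \'etale over $\mathcal{J}$. Let $S$ be the fiber product over $H^\circ$ of $Z_1,\dots,Z_g$, of the scheme of bases of $\mathcal{J}[2]$, and of the smooth locus of the universal curve. Then $S\to H^\circ$ is smooth. The curve over $S$ has a section, so the universal classes $\xi_i$ are represented by line bundles. A $K$-point of $S$ with smooth fiber gives a curve with property 1, together with a Klein system.

The pairs $(\xi_i,\mu_i)$ on $C_0$, a basis of the 2-torsion of $\prod X_i$ and a smooth rational point of $C_0$ define a point $s_0'\in S(K)$ above $s_0$. Apply Lemma \ref{fam} to $S_F$ and to the bundle of Lemma \ref{tate}. Then $h_i(\rho_0)$ represents $\pi T_i$ in $F^*/N_\alpha$. The squares are open in $F^*$, so
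$$\Omega=\{\rho\in R(F)\mid h_i(\rho)\equiv h_i(\rho_0)\text{ for all }i\}$$
is an open neighbourhood of $\rho_0$. Its image in $S(F)$ is open, and it meets $S(K)$ in an open neighbourhood $V'$ of $s_0'$. The smooth curves in $V'$ have property 2. We take for $V$ the image of $V'$ in $H(K)$. $\square$

\begin{cor}\label{local}
Let $C$ be a smooth curve over $K$ with a rational point and with property 2 of Theorem \ref{open}. Let $K'/K$ be an extension of odd degree. Then the group
$$H^{m+2}_{nr}\big(K'(\SU_C(r))/K'\big)$$
contains a non-constant class for every $m$ with $m_0\leq m\leq g$. If $K$ has 2-cohomological dimension 2, assertions 1--3 of Theorem \ref{A} hold for $\SU_C(r)$ over $K'$.
\end{cor}

\textit{Proof:} The tuple $\xi=(\xi_1,\dots,\xi_m)$ is a Klein system over $K'$. By Lemma \ref{symbol} we have $U_\xi(\E)\neq 0$. The algebra $F\otimes_KK'$ has a residue field of odd degree over $F$, and the class stays non-zero there. Theorem \ref{crit} gives the first statement, and Proposition \ref{known} gives assertions 1 and 2.

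If $\SU_C(r)$ is stably birational to $Y$ over $K'$, the case $m=g$ shows that $H^{g+2}(K'(Y))\neq 0$. The field $K'(Y)$ has 2-cohomological dimension at most $\dim Y+2$, so $\dim Y\geq g$. $\square$

Each of the properties excluded by assertions 1--3 is preserved by extension of the ground field. So it is enough to prove the assertions after such an extension.

\medskip

\textit{Proof of Theorem \ref{A}:} Take $K=\bar k(w)((\pi))$, with $w$ a variable. This field has 2-cohomological dimension 2.

Let $H_j$ be the $k$-variety of smooth tricanonical curves with $j$ distinct marked points. It is smooth and geometrically irreducible. The set $V$ is Zariski dense in $H_K$, and a smooth curve in $V$ has infinitely many $K$-points. So the preimage of $V$ in $H_j(K)$ is open and non-empty.

The field $K$ has infinite transcendence degree over $k$, so the tuples that are algebraically independent over $k$ are dense in every power of $K$. Using \'etale coordinates on $H_j$, we find in this preimage a point lying over the generic point of $H_j$. It gives an embedding $K_0\subset K$ under which the generic curve becomes a smooth curve in $V$. By property 1, the embedding extends to the field $K_1$ of the 2-torsion points of the Jacobian.

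If $K_2/K_1$ has odd degree, then $K_2\otimes_{K_1}K$ has a residue field $K'$ of odd degree over $K$. The assertions hold over $K'$ by Corollary \ref{local}, hence over $K_2$. $\square$

\medskip

\textit{Proof of Corollary \ref{Cc}:} Let $Y$ be the total space. Suppose that $Y\times\pr^a$ is birational to $\mathcal{M}_{g,j}\times\pr^b$. The general fibers of both varieties over $\mathcal{M}_{g,j}$ are unirational, and the base is not uniruled. So the two projections are the maximal rationally connected fibrations, and the birational map lies over a birational automorphism of $\mathcal{M}_{g,j}$. The generic fiber of $Y$ is then stably rational, contrary to Theorem \ref{A}. $\square$

\subsection{Curves over the rational numbers}

We now assume that $r\equiv 2\bmod 4$, that is, $n=2$. In this case we can write down smooth curves with property 2.

\begin{prop}\label{hyper}
Let $a_1,\dots,a_g\in K^*$ and $b_i=\pi^2a_i$. Suppose that $a_i\equiv d_i$ for all $i$, and that $v(b_i)<v(a_{i+1})$ for $i<g$. Then the curve
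$$C:\quad y^2=P(x)=x\prod_{i=1}^g(x-a_i)(x-b_i)$$
has properties 1 and 2 of Theorem \ref{open}.
\end{prop}

\textit{Proof:} Property 1 is clear. We will use repeatedly that $a-b\equiv b-a\equiv a$ when $v(a)<v(b)$. Let $\xi_i$ be the class of $(a_i,0)-(b_i,0)$.

Over any extension $L$ of $K$, the 2-descent map embeds $\Pic^0(C_L)/2$ in $\prod_eL^*/L^{*2}$, where $e$ runs over the roots of $P$ \cite{sch}. For a root $e'$, the class of $(e',0)-\infty$ has component $e'-e$ at $e\neq e'$, and component $P'(e')$ at $e'$.

At a root $e\neq a_i,b_i$, the component of $\xi_i$ is $(a_i-e)/(b_i-e)$. This is $\equiv 1$ if $v(e)<v(a_i)$, and $\equiv a_i/b_i\equiv 1$ if $v(e)>v(b_i)$. Next, if $l\neq i$ and $v(a_i)\leq v(x)\leq v(b_i)$, the product $(x-a_l)(x-b_l)$ is a square. Hence
$$P'(a_i)\equiv a_i(a_i-b_i)\equiv 1,\qquad P'(b_i)\equiv b_i(b_i-a_i)\equiv 1.$$
The two remaining components of $\xi_i$ are therefore $\equiv a_i-b_i\equiv d_i$. So $\xi_i$ is divisible by 2 over $K(\sqrt{d_i})$, and $(\xi_1,\dots,\xi_g)$ is a Klein system.

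Put $t_i=\pi a_iT_i$ and $f=\prod_i(x-t_i)$. Since $v(a_i)<v(t_i)<v(b_i)$, we have
$$P(t_i)\equiv t_i(t_i-a_i)(t_i-b_i)\equiv d_i .$$
So the zeros of $f$ have residue fields $F(\sqrt{d_i})$, and its pole has even order. The pair $(\alpha,f)$ is admissible, and by Lemma \ref{real} it comes from an $A$-bundle. Finally
$$\nu_f(\xi_i)=\prod_l\frac{a_i-t_l}{b_i-t_l}\equiv\frac{a_i}{t_i}\equiv\pi T_i,$$
because the factors with $l\neq i$ are squares. $\square$

\medskip

\textit{Proof of Theorem \ref{B}:} Take $K=\QQ_5$, $\pi=5$ and $w=2$. This field contains $\sqrt{-1}$ and has cohomological dimension 2. Proposition \ref{hyper} and Corollary \ref{local} apply with $a_i=5^{4i}d_i$, which gives a hyperelliptic curve over $\QQ$ in every genus $g\geq 3$. The curve displayed in the theorem corresponds to $(a_1,a_2,a_3)=(2,\,5^3,\,2\cdot 5^7)$.

Now let $g=3$. The set $V$ of Theorem \ref{open} is Zariski dense, so it contains a smooth non-hyperelliptic curve. Its canonical model is a plane quartic over $\QQ_5$. Locally on the space of smooth quartic forms we can extend the given basis of $H^0(\omega^3)$, and this defines a morphism to $H$. So all the quartic forms in a non-empty open subset of $\QQ_5^{15}$ define curves isomorphic to members of $V$. After scaling, this subset contains a congruence class of integral forms modulo a power of 5. Such a class has positive density, and Corollary \ref{local} applies to each of its members. $\square$

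\end{document}
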